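\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\KK}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{para}{}[subsection]
\newenvironment{npar}[1]{\begin{para}\textbf{#1.}}{\end{para}}
\numberwithin{equation}{section}

\begin{document}

\title{Reduced Binary Forms and a Uniform Roth Theorem}
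\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Evertse proved that an integral binary form of degree $r$ and discriminant $D\neq0$ which splits in a fixed number field is equivalent to a form of height $O(|D|^{21/(r-1)})$. We show that the best exponent in this estimate is asymptotic to $2/r$. For the resultant of two forms of large degree, we replace the exponents $1/718$ of Evertse and $1/17$ of Evertse--Gy\H{o}ry by $1/4-\epsilon$ and $1/2-\epsilon$, which are again asymptotically optimal. The three results come from a version of Roth's Theorem with moving targets in which the number of exceptions is bounded independently of the number field and of the set of places.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The discriminant $D(F)$ of a binary form $F\in\Z[X,Y]$ does not change when $F$ is replaced by $F_U:=F\circ U$ with $U\in\GL_2(\Z)$. A basic problem of reduction theory is to find $U$ such that the height $H(F_U)$, that is, the largest absolute value of a coefficient, is small in terms of $D(F)$.

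Quadratic and cubic forms were treated by Lagrange and Hermite. In arbitrary degree, Birch and Merriman \cite{BM} proved that the forms of given non-zero discriminant fall into finitely many classes, and Evertse and Gy\H{o}ry \cite{EG91} made this effective; see \cite{EGsurvey} for a survey. A much better dependence on the discriminant is available when the splitting field $L$ is fixed. Evertse \cite{Ev93} showed that, for $F$ of degree $r$ and a suitable $U$,
\begin{equation}\label{eq:Ev}
H(F_U)\le C(r,L)\,|D(F)|^{21/(r-1)}.
\end{equation}

There are two companion results for the resultant. Let $F$, $G$ have degrees $r,s\ge3$, and suppose that $FG$ has no multiple factor. With constants depending on the degrees, on the splitting field of $FG$ and on $\epsilon$, Evertse \cite{Ev98} and Evertse--Gy\H{o}ry \cite{EG93} proved respectively
\begin{align}
|R(F,G)|&\gg \min_U\big(H(F_U)^sH(G_U)^r\big)^{1/718},\label{eq:Ev2}\\
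|R(F,G)|&\gg \big(|D(F)|^{s/(r-1)}|D(G)|^{r/(s-1)}\big)^{1/17-\epsilon}.\label{eq:EG}
\end{align}
The proofs apply Roth's Theorem or the Subspace Theorem to identities between a few roots at a time. To our knowledge the three exponents have not been improved since, and their true size has remained unknown.

In this article we determine it as the degrees tend to infinity. The numbers $21$, $1/718$ and $1/17$ can be replaced by $2+o(1)$, $1/4-o(1)$ and $1/2-o(1)$, and the values $2$, $1/4$ and $1/2$ are best possible. Like those in \eqref{eq:Ev}--\eqref{eq:EG}, our constants are ineffective. We do not determine the exponents in a fixed degree, and we claim no improvement in small degree.

A discriminant is small only if the roots gather in clusters. If we single out $q$ roots at random, the members of a large cluster are good approximations to one of them. This suggests using Roth's Theorem with moving targets, proved by Vojta \cite{Vojta} with a method of Steinmetz \cite{Steinmetz}. However, that theorem needs the targets to have much smaller height than the approximations, whereas conjugate roots have the same height. One could instead count the exceptional approximations. But the classical bounds \cite[\S\S6.4--6.5]{BG} grow exponentially with the number of places involved, and $L$ may have $r!$ archimedean places.

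Our Main Theorem removes both difficulties. The height of the targets enters with an arbitrarily small coefficient $\epsilon$, and the number of exceptions is bounded in terms of $q$ and $\epsilon$ alone. The nearest precedent we know for such uniformity is the theorem of Evertse, Gy\H{o}ry, Stewart and Tijdeman \cite{EGST} that all but finitely many classes of $S$-unit equations in two unknowns have at most two solutions. As in Caporaso--Harris--Mazur \cite{CHM}, uniformity is obtained by regarding many solutions as a single point of a product. The main task is to deal with the case where this point lies on a subvariety of small dimension and unknown degree.

A proof of Vojta's conjecture has recently been announced \cite{OAI}. Inequalities of that kind are known to yield versions of \eqref{eq:Ev} with a constant independent of $L$ and some exponent depending on $r$ (see \cite[\S1]{Ev04} and \cite{EGsurvey}). We are not aware of a derivation from them of the results stated here, and we do not use \cite{OAI}. Our only Diophantine input is the Subspace Theorem.

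\medskip
The plan of the paper is the following.

Section \ref{sec:statements} contains the results on binary forms, the examples showing that they are sharp, and the Main Theorem (Theorem \ref{thm:main}). The results on binary forms are deduced there from an intermediate statement, the Cluster Inequality (Theorem \ref{thm:cluster}). In Section \ref{sec:cluster} the Cluster Inequality is derived from the Main Theorem.

In Section \ref{sec:limit} we recast the Subspace Theorem as an inequality for valuations on a field of sequences. We then prove a general principle (Theorem \ref{thm:runge}) which passes from a bounded number of places to any number of places.

Section \ref{sec:proof} reduces the Main Theorem to three propositions. Two of them are proved in Section \ref{sec:independent}. The third and decisive one, on points generating a field of bounded transcendence degree, is proved in Section \ref{sec:dependent}.

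\subsection*{Conventions}

\begin{para}
Let $K$ be a number field. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a usual one of $\Q$, and $n_v:=[K_v:\Q_v]/[K:\Q]$. The norm $\|\cdot\|_v$ on $K^2$ is the hermitian norm if $v$ is archimedean and the sup-norm otherwise. For $x,y\in\P^1(K)$, given by coordinate vectors, put
\[
h(x):=\sum_v n_v\log\|x\|_v\ge0,\qquad d_v(x,y):=\frac{|\det(x,y)|_v}{\|x\|_v\|y\|_v}\le 1 .
\]
The function $d_v$ is a distance. For $x\ne y$ put $\lambda_v(x,y):=-n_v\log d_v(x,y)\ge 0$. The product formula gives $\sum_v\lambda_v(x,y)=h(x)+h(y)$.
\end{para}

\begin{para}
Let $S$ be a finite set of places, let $a=(a_1,\dots,a_q)\in\P^1(K)^q$, and let $x\in\P^1(K)$ be distinct from the $a_b$. We write
\[
h(a):=\sum_{b=1}^q h(a_b),\qquad m_S(x,a):=\sum_{v\in S}\max_{1\le b\le q}\lambda_v(x,a_b).
\]
Thus we have Liouville's inequality
\begin{equation}\label{eq:liouville}
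m_S(x,a)\le q\,h(x)+h(a).
\end{equation}
\end{para}

\begin{para}
On $\P^1(\C)$ we use the distance $d$ given by the same formula, and $\lambda:=-\log d$. For a real matrix $g$ of determinant $\pm1$ put $\beta_g(x):=\log(\|gx\|/\|x\|)$. Then
\begin{equation}\label{eq:cocycle}
\lambda(gx,gy)=\lambda(x,y)+\beta_g(x)+\beta_g(y).
\end{equation}
The letter $L$ always denotes a finite Galois extension of $\Q$ contained in $\C$.
\end{para}

\section{Statement of the results}\label{sec:statements}

\subsection{Discriminants and resultants}

\begin{npar}{The inequalities}
Our results on binary forms are the following.

\begin{theorem}\label{thm:disc}
For every $\epsilon>0$ there is an integer $r_0$ with the following property. For every $r\ge r_0$ and every $L$ there is $C=C(r,L,\epsilon)$ such that each binary form $F\in\Z[X,Y]$ of degree $r$ and non-zero discriminant which splits over $L$ satisfies
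\[
\min_{U\in\GL_2(\Z)}H(F_U)\le C\,|D(F)|^{(2+\epsilon)/r}.
\]
\end{theorem}

\begin{theorem}\label{thm:res}
For every $0<\epsilon<1/4$ there is an integer $r_0$ with the following property. For all $r,s\ge r_0$ and every $L$ there is $C=C(r,s,L,\epsilon)>0$ such that, if $F,G\in\Z[X,Y]$ are binary forms of degrees $r,s$ whose product splits over $L$ and has no multiple factor, then
\begin{align}
|R(F,G)|&\ge C\min_{U\in\GL_2(\Z)}\big(H(F_U)^sH(G_U)^r\big)^{1/4-\epsilon},\label{eq:res1}\\
|R(F,G)|&\ge C\big(|D(F)|^{s/(r-1)}|D(G)|^{r/(s-1)}\big)^{1/2-\epsilon}.\label{eq:res2}
\end{align}
\end{theorem}
\end{npar}

\begin{npar}{Optimality}
Let $r=2m$ and $s=2m'$. For a positive integer $y$ consider
\[
F=\prod_{j=1}^{m}\big((X-jY)^2+y^2Y^2\big),\qquad G=\prod_{j=m+1}^{m+m'}\big((X-jY)^2+y^2Y^2\big).
\]
These forms split over $\Q(i)$, with roots $j\pm iy$. As $y\to\infty$,
\[
|D(F)|\asymp y^{r^2/2},\qquad |D(G)|\asymp y^{s^2/2},\qquad |R(F,G)|\asymp y^{rs/2}.
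\]
Any $U\in\GL_2(\Z)$ has a column whose second entry is non-zero. The value of $F$ at this column is a coefficient of $F_U$ and is at least $y^r$. Hence $H(F_U)\ge y^r$, and likewise $H(G_U)\ge y^s$. So in even degrees the exponent in Theorem \ref{thm:disc} cannot be smaller than $2/r$, and those in \eqref{eq:res1} and \eqref{eq:res2} cannot exceed $1/4$ and $1/2$.

To reach odd degrees, multiply $F$ by $Y$, or $G$ by $X$, or both. This leaves $|D(F)|$ unchanged, does not decrease $|D(G)|$, and multiplies the resultant by $O(y^r)$. The lower bounds for the heights persist up to a constant, by the multiplicativity of the Mahler measure.

Together with Theorems \ref{thm:disc} and \ref{thm:res}, this shows that \emph{the best exponent in \eqref{eq:Ev} valid for all $L$ is $(2+o(1))/r$, and the best exponents in \eqref{eq:Ev2} and \eqref{eq:EG} tend to $1/4$ and $1/2$ as $\min\{r,s\}\to\infty$.}
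\end{npar}

\subsection{The Main Theorem and the Cluster Inequality}

\begin{npar}{A uniform Roth Theorem}
Everything rests on the next statement.

\begin{theorem}[Main Theorem]\label{thm:main}
For every integer $q\ge1$ and every $\epsilon>0$ there is an integer $N=N(q,\epsilon)$ with the following property. For every number field $K$ and every finite set $S$ of places of $K$ there is $c=c(K,S,q,\epsilon)\ge0$ such that, for all $a\in\P^1(K)^q$, the points $x\in\P^1(K)\setminus\{a_1,\dots,a_q\}$ with
\begin{equation}\label{eq:main}
m_S(x,a)>(2+\epsilon)h(x)+\epsilon\, h(a)+c
\end{equation}
\begin{enumerate}
\item all satisfy $h(x)\le N\,h(a)$;
\item are at most $N$ in number.
\end{enumerate}
\end{theorem}

Assertion (1) is a form of Roth's Theorem with moving targets and is essentially known (\textit{cf.} \cite{BvdP}, \cite{Vojta}, \cite[Theorem 6.5.2]{BG}). What is new is assertion (2), with $N$ independent of $K$ and $S$.
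\end{npar}

\begin{npar}{Configurations}
A \emph{configuration} is a finite set $Z\subset\P^1(L)$, stable under $\Gal(L/\Q)$, with positive Galois-invariant weights $(w_x)_{x\in Z}$ of sum $1$. We put $w:=\max w_x$ and always assume $w\le1/4$. For $\eta\ge0$ let $g_\eta:=\diag(e^{-\eta},e^{\eta})$ and
\[
h_\eta(x):=h(x)+\frac1{[L:\Q]}\sum_{\sigma\in\Gal(L/\Q)}\beta_{g_\eta}(\sigma x).
\]
We set $h(Z):=\sum w_xh(x)$ and $h_\eta(Z):=\sum w_xh_\eta(x)$. By Galois invariance, $h_\eta(Z)=\sum w_x(h(x)+\beta_{g_\eta}(x))$.

We have $h_\eta((1:0))=-\eta$. Any other point has a coordinate vector $(\xi,1)$, and computing with it gives $h_\eta(x)\ge\eta$. Since also $|\beta_{g_\eta}|\le\eta$, we obtain
\begin{equation}\label{eq:eta}
0\le\eta\le\frac{h_\eta(Z)}{1-2w},\qquad h(Z)\le h_\eta(Z)+\eta\le\Big(1+\frac1{1-2w}\Big)h_\eta(Z).
\end{equation}
\end{npar}

\begin{npar}{Clusters}
Fix $Z$ and $\eta$, and write $g=g_\eta$. For $x\ne y$ in $Z$ let $\lambda^*(x,y)$ be the maximum of $\min_j\lambda(gz_j,gz_{j+1})$ over all chains $x=z_0,\dots,z_k=y$ of distinct points of $Z$. By the triangle inequality,
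\begin{equation}\label{eq:star}
\lambda(gx,gy)\le\lambda^*(x,y)\le\lambda(gx,gy)+\log\#Z.
\end{equation}
For $t\ge0$, the relation ``$x=y$ or $\lambda^*(x,y)>t$'' is an equivalence relation. Its classes are the \emph{$t$-clusters}. Let $\mu_x(t)$ be the total weight of the points other than $x$ in the $t$-cluster of $x$. For $\kappa\ge2$ put
\[
I_\kappa(Z,\eta):=\int_0^\infty\sum_{x\in Z}w_x\min\{1,\kappa\mu_x(t)\}\,dt .
\]
Roughly, this is the mean depth down to which a point of $Z$ stays in a cluster of weight at least $1/\kappa$. It obeys Roth's exponent:

\begin{theorem}[Cluster Inequality]\label{thm:cluster}
For all $\kappa\ge2$ and $\epsilon>0$ there is $w_0=w_0(\kappa,\epsilon)>0$ such that, for every $L$, every configuration $Z\subset\P^1(L)$ with $w\le w_0$ and every $\eta\ge0$,
\[
I_\kappa(Z,\eta)\le(2+\epsilon)\,h_\eta(Z)+O(1).
\]
The implied constant depends only on $L$, $\#Z$, $\kappa$ and $\epsilon$.
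\end{theorem}
\end{npar}

\subsection{From the Cluster Inequality to binary forms}

\begin{npar}{Balanced position}
We choose coordinates by minimising a norm along an orbit. This is the reduction method of Hermite and Julia (see \cite{SC}). The minimum is the archimedean term in the comparison between the height of a semi-stable point and that of its image in the quotient \cite{Burnol,Maculan}.

\begin{lem}\label{lem:balanced}
Let $Z$ be a configuration. There are $U\in\GL_2(\Z)$ and $\eta\ge0$ such that every $t$-cluster of $(UZ,\eta)$ with $t\ge t_0$ has weight at most $1/2$. Here $t_0\ge0$ depends only on the list of weights.
\end{lem}

\begin{proof}
Consider $\Phi(\gamma)=\sum w_x\beta_\gamma(x)$ on $\SL_2(\R)$. Suppose that $\gamma$ has operator norm $e^u$ and most contracted direction $\xi$. Then $\beta_\gamma(x)\ge\max\{-u,\,u+\log d(x,\xi)\}$. At most one point of $Z$ can be very close to $\xi$, so $\Phi(\gamma)\ge(1-2w)u-O_Z(1)$. Hence $\Phi$ attains its minimum, say at $\gamma_0$.

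Suppose that $J\subset\gamma_0Z$ has weight $\mu>1/2$ and diameter $\delta$. The weighted set $\gamma_0Z$ is stable under complex conjugation, so $J$ contains some point together with its conjugate. Therefore $J$ lies within distance $2\delta$ of a real point $\xi$. Let $\gamma\in\SL_2(\R)$ act by $e^{-1}$ on $\xi$ and by $e$ on its orthogonal. Then
\[
0\le\Phi(\gamma\gamma_0)-\Phi(\gamma_0)\le\mu\log(e^{-1}+2e\delta)+1-\mu .
\]
At $\delta=0$ the right-hand side is $1-2\mu<0$. As $\mu$ takes finitely many values, $\delta$ is bounded below by a positive number depending only on the weights.

By Gauss reduction, $\gamma_0=\gamma_1g_\eta U$ with $U\in\GL_2(\Z)$, $\eta\ge0$ and $\gamma_1$ in a fixed compact subset of $\GL_2(\R)$. The matrix $\gamma_1$ changes distances by a bounded factor, so a similar lower bound holds in $g_\eta UZ$. Finally, the image under $g_\eta$ of a $t$-cluster has diameter at most $e^{-t}\#Z$ by \eqref{eq:star}.
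\end{proof}
\end{npar}

\begin{npar}{Forms and their zeros}
Multiplying $F$ by a positive integer $m$ multiplies $H(F)$ by $m$, $D(F)$ by $m^{2r-2}$ and $R(F,G)$ by $m^s$. So it suffices to prove Theorems \ref{thm:disc} and \ref{thm:res} for primitive forms.

Let $Z_F\subset\P^1(L)$ be the set of zeros of $F$. Choose coordinate vectors $\hat x\in\C^2$ such that $F=\prod_{x\in Z_F}\det(\,\cdot\,,\hat x)$. Gauss's Lemma and the product formula give $\sum\log\|\hat x\|=\sum h(x)$. It follows that
\begin{equation}\label{eq:forms}
\log H(F)\le\sum_{x\in Z_F}h(x)+r\log2,\qquad \sum_{x\in Z_F}\log\|g_\eta\hat x\|=\sum_{x\in Z_F}h_\eta(x).
\end{equation}
Moreover $|D(F)|$ is the product of the $|\det(\hat x,\hat y)|$ over ordered pairs of distinct points of $Z_F$, and $|R(F,G)|$ is the same product over $Z_F\times Z_G$. We evaluate these products by means of
\begin{equation}\label{eq:det}
\log|\det(\hat x,\hat y)|=\log\|g_\eta\hat x\|+\log\|g_\eta\hat y\|-\lambda(g_\eta x,g_\eta y).
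\end{equation}
In the next two paragraphs $O(1)$ depends only on the degrees, $L$ and $\epsilon$.
\end{npar}

\begin{npar}{Proof of Theorem \ref{thm:disc}}
Give the points of $Z=Z_F$ the weight $1/r$. Replacing $F$ by an equivalent form, we may assume that Lemma \ref{lem:balanced} holds with $U=1$. Write $g=g_\eta$, fix a small $\delta>0$, and let $r$ be large in terms of $\delta$.

For $t\ge t_0$ we have $\mu_x(t)=\frac12\min\{1,2\mu_x(t)\}$. Hence \eqref{eq:star} and Theorem \ref{thm:cluster} give
\begin{align*}
\frac1{r^2}\sum_{x\ne y}\lambda(gx,gy)&\le\int_0^\infty\sum_x w_x\mu_x(t)\,dt\\
&\le t_0+\tfrac12I_2(Z,\eta)\le(1+\delta)h_\eta(Z)+O(1).
\end{align*}
By \eqref{eq:forms} and \eqref{eq:det},
\[
\log|D(F)|=2r(r-1)h_\eta(Z)-\sum_{x\ne y}\lambda(gx,gy)\ge r^2\Big(1-\delta-\frac2r\Big)h_\eta(Z)-O(1).
\]
On the other hand, \eqref{eq:forms} and \eqref{eq:eta} give
\[
\log H(F)\le r\Big(1+\frac{r}{r-2}\Big)h_\eta(Z)+O(1).
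\]
The theorem follows on taking $\delta$ small and $r$ large in terms of $\epsilon$. \qed
\end{npar}

\begin{npar}{Proof of Theorem \ref{thm:res}}
Let $Z=Z_F\sqcup Z_G$, with weights $1/(2r)$ on $Z_F$ and $1/(2s)$ on $Z_G$. Again we may assume that Lemma \ref{lem:balanced} holds with $U=1$, and we write $g=g_\eta$. Fix $0<\delta\le1/2$ and $\kappa\ge8$. Let $r,s$ be so large that $w\le1/\kappa$ and
\[
I_\kappa(Z,\eta)\le(2+2\delta)h_\eta(Z)+O(1).
\]
Let $Q$ be the mean of $\lambda(gx,gy)$ over $Z_F\times Z_G$. Let $Q_F$ and $Q_G$ be its means over pairs of distinct points of $Z_F$ and of $Z_G$. Put $\Delta:=|D(F)|^{s/(r-1)}|D(G)|^{r/(s-1)}$. By \eqref{eq:forms} and \eqref{eq:det},
\begin{equation}\label{eq:RDelta}
\frac{\log|R(F,G)|}{rs}=2h_\eta(Z)-Q,\qquad\frac{\log\Delta}{2rs}=2h_\eta(Z)-\frac{Q_F+Q_G}2 .
\end{equation}

For a $t$-cluster $J$ put
\[
\alpha:=\frac{\#(J\cap Z_F)}r,\qquad\alpha':=\frac{\#(J\cap Z_G)}s,\qquad i(J):=\sum_{x\in J}w_x\min\{1,\kappa\mu_x(t)\}.
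\]
Its weight is $\omega=(\alpha+\alpha')/2$. We have
\[
Q\le\int_0^\infty\sum_J\alpha\alpha'\,dt,\qquad I_\kappa(Z,\eta)=\int_0^\infty\sum_Ji(J)\,dt .
\]
Call $J$ \emph{light} if $\omega\le2/\kappa$, and \emph{heavy} otherwise. If $J$ is heavy, then $\mu_x(t)\ge1/\kappa$ for all $x\in J$, so $i(J)=\omega$. If $J$ is light, then $\kappa\mu_x(t)\le2$, so
\begin{equation}\label{eq:light}
\alpha\alpha'\le2\sum_{x\in J}w_x\mu_x(t)\le\frac4\kappa\,i(J).
\end{equation}

For a heavy cluster with $t\ge t_0$ we have $\alpha\alpha'\le\omega^2\le\omega/2$. Thus $\alpha\alpha'\le i(J)/2$ for all clusters with $t\ge t_0$. Hence $Q\le(1+\delta)h_\eta(Z)+O(1)$, and
\begin{equation}\label{eq:Rlower}
\log|R(F,G)|\ge(1-\delta)\,rs\,h_\eta(Z)-O(1).
\end{equation}
By \eqref{eq:forms} and \eqref{eq:eta},
\[
s\log H(F)+r\log H(G)\le2rs\Big(1+\frac1{1-2w}\Big)h_\eta(Z)+O(1).
\]
This proves \eqref{eq:res1} when $\delta$ and $w$ are small enough.

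For \eqref{eq:res2}, let $p=\alpha(r\alpha-1)/(r-1)$ be the proportion of pairs of distinct points of $Z_F$ that lie in $J$. Define $p'$ likewise for $Z_G$. Then $p\ge\max\{0,\alpha^2-\alpha/r\}$, and $Q_F=\int\sum_Jp\,dt+O(1)$ by \eqref{eq:star}; the same holds for $G$. For a heavy cluster,
\[
\alpha\alpha'\le\frac{\alpha^2+\alpha'^2}2\le\frac{p+p'}2+2w\omega\le\frac{p+p'}2+\frac4\kappa\,i(J).
\]
By \eqref{eq:light} the resulting inequality is also true for light clusters. Therefore
\[
Q\le\frac{Q_F+Q_G}2+\frac{12}\kappa\,h_\eta(Z)+O(1).
\]
Inserting this in \eqref{eq:RDelta} and using \eqref{eq:Rlower}, we find
\[
\Big(1+\frac{24}\kappa\Big)\log|R(F,G)|\ge\frac12\log\Delta-O(1).
\]
This proves \eqref{eq:res2} when $\kappa$ is large enough. \qed
\end{npar}

\section{From the Main Theorem to the Cluster Inequality}\label{sec:cluster}

\subsection{A fixed set of targets}

\begin{npar}{Choice of the parameters}
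Fix $0<\delta<1/2$ and an integer $q\ge1$ with $(1-1/\kappa)^q\le\delta$. We apply Theorem \ref{thm:main} with $q+2$ targets and with $\epsilon':=\delta/(q+1)$, taking $K=L$ and for $S$ the set of archimedean places. The integer $N=N(q+2,\epsilon')$ depends only on $\kappa$ and $\delta$.

Write $g=g_\eta$. For $a\in Z^q$, let $a^+$ be the tuple obtained by appending $(1:0)$ and $(0:1)$ to $a$. Thus $h(a^+)=h(a)$. For $x\in Z$ distinct from the $a_b$, put
\[
m_\eta(x,a):=\frac1{[L:\Q]}\sum_{\sigma\in\Gal(L/\Q)}\max_b\lambda(g\sigma x,g\sigma a_b).
\]
If $x$ is one of the $a_b$, put $m_\eta(x,a):=0$.
\end{npar}

\begin{npar}{Change of norm}
The two extra targets allow us to remove $g$.

\begin{lem}\label{lem:frame}
If $x\in Z$ does not occur in $a^+$, then
\[
m_\eta(x,a)-2h_\eta(x)\le m_S(x,a^+)-2h(x)+\log\sqrt8 .
\]
\end{lem}

\begin{proof}
Let $z=\sigma x$ and $y=\sigma a_b$. The points $(1:0)$ and $(0:1)$ are fixed by $g$, and one of them, say $o$, satisfies $d(gy,go)\ge1/\sqrt2$. By \eqref{eq:cocycle} and the triangle inequality,
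\begin{align*}
\lambda(gz,gy)&\le\lambda(gz,gy)+\lambda(gz,go)-\lambda(gy,go)+\log\sqrt2\\
&=\lambda(z,y)+\lambda(z,o)-\lambda(y,o)+2\beta_g(z)+\log\sqrt2\\
&\le\max\{\lambda(z,y),\lambda(z,o)\}+2\beta_g(z)+\log\sqrt8 .
\end{align*}
Take the maximum over $b$ and the mean over $\sigma$.
\end{proof}

Call $x\in Z$ \emph{special} if it occurs in $a^+$ or is one of the exceptions of Theorem \ref{thm:main} for $a^+$. There are at most $N+q+2$ special points, and they satisfy $h(x)\le Nh(a)$. For them we use \eqref{eq:liouville}, \eqref{eq:cocycle} and $h_\eta(x)\ge-\eta$, which give
\[
m_\eta(x,a)\le2h_\eta(x)+(qN+1)h(a)+4\eta .
\]
For the other points, Lemma \ref{lem:frame} gives
\[
m_\eta(x,a)\le2h_\eta(x)+\epsilon'\big(h(x)+h(a)\big)+O(1).
\]
Summing with the weights $w_x$,
\begin{multline}\label{eq:fixeda}
\sum_xw_x\,m_\eta(x,a)\le2h_\eta(Z)+\epsilon'\big(h(Z)+h(a)\big)\\
+(N+q+2)\,w\,\big((qN+1)h(a)+4\eta\big)+O(1).
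\end{multline}
\end{npar}

\subsection{Random targets: proof of Theorem \ref{thm:cluster}}

Choose $a_1,\dots,a_q$ independently in $Z$ according to the weights, and let $\mathcal E$ be the expectation of the left-hand side of \eqref{eq:fixeda}. The expectation of $h(a)$ is $q\,h(Z)$. By \eqref{eq:eta} we have $\eta\le2h_\eta(Z)$ and $h(Z)\le3h_\eta(Z)$. Hence
\[
\mathcal E\le(2+3\delta+C'w)\,h_\eta(Z)+O(1),
\]
where $C'$ depends only on $\kappa$ and $\delta$.

The weights are Galois-invariant, so every $\sigma$ makes the same contribution to $\mathcal E$. The probability that no $a_b$ equals $x$ and that some $a_b$ lies in the $t$-cluster of $x$ is $\phi_x(\mu_x(t))$, where
\[
\phi_x(\mu):=(1-w_x)^q-(1-w_x-\mu)^q .
\]
So \eqref{eq:star} yields
\[
\mathcal E\ge\int_0^\infty\sum_xw_x\,\phi_x(\mu_x(t))\,dt-\log\#Z .
\]
The function $\phi_x$ is increasing and concave on $[0,1-w_x]$. It vanishes at $0$, and $\phi_x(1/\kappa)\ge1-qw-\delta$. Therefore $\phi_x(\mu)\ge(1-qw-\delta)\min\{1,\kappa\mu\}$, and
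\[
(1-qw-\delta)\,I_\kappa(Z,\eta)\le(2+3\delta+C'w)\,h_\eta(Z)+O(1).
\]
It remains to choose $\delta$ small in terms of $\epsilon$, and then $w_0$ small in terms of $\kappa$ and $\delta$. \qed

\section{The Subspace Theorem in the limit}\label{sec:limit}

In this section $K$ is a number field and $S$ is a finite set of places of $K$.

\subsection{A field of sequences}

\begin{npar}{Valuations and heights}\label{par:field}
We pass to the limit along an ultrafilter, as in the theory of globally valued fields \cite{GVF}. Fix a non-principal ultrafilter on $\N$; the words ``limit'' and ``almost all'' refer to it. Let $K^*$ be the field of sequences $f=(f_\nu)$ in $K$, modulo equality for almost all $\nu$.

A \emph{scale} is a sequence of positive real numbers $H_\nu\to\infty$. Given a scale, the elements $f\in K^*$ with $\lim h((1:f_\nu))/H_\nu<\infty$ form a field $\KK$ containing $K$. For each $v\in S$, archimedean or not,
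\[
\ord_v(f):=-\lim\frac{n_v\log|f_\nu|_v}{H_\nu}
\]
is a real valuation on $\KK$ which is trivial on $K$.

By a \emph{space} we mean a non-zero finite-dimensional $K$-subspace of $\KK$. If a space $W$ is spanned by $f_1,\dots,f_k$, put
\[
\ord_v(W):=\min_j\ord_v(f_j),\qquad\hgt(W):=\lim\frac1{H_\nu}\sum_{v}n_v\log\max_j|f_{j,\nu}|_v ,
\]
the sum being over all places of $K$. These numbers do not depend on the generators. For $f\in W$ put
\[
\ord_v(f;W):=\ord_v(f)-\ord_v(W)\ge0 .
\]
If $WW'$ denotes the span of the products, then
\begin{gather*}
\hgt(WW')=\hgt(W)+\hgt(W'),\\
\ord_v(ff';WW')=\ord_v(f;W)+\ord_v(f';W').
\end{gather*}
In particular, if $1\in W'$, then $W\subset WW'$ and $\ord_v(f;WW')\ge\ord_v(f;W)$. We shall use this without comment.
\end{npar}

\begin{npar}{The basic inequality}
We recall the Subspace Theorem of Schmidt and Schlickewei \cite[Theorem 7.2.2]{BG}. For each $v\in S$ let $L_{v,1},\dots,L_{v,k}$ be independent linear forms on $K^k$, and let $\delta>0$. Write $|y|_v=\max_j|y_j|_v$. Then all $y\in K^k$ outside a finite union of proper linear subspaces satisfy
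\[
\sum_{v\in S}\sum_{j=1}^kn_v\log\frac{|y|_v}{|L_{v,j}(y)|_v}\le(k+\delta)\sum_{v}n_v\log|y|_v .
\]
Following \cite{FW,CZ}, we apply it to spaces of functions filtered by order of vanishing.

\begin{prop}\label{prop:subspace}
Let $V\subset W$ be spaces. For each $v\in S$ let $\mathcal B_v$ be a linearly independent subset of $V$. Then
\[
\sum_{v\in S}\sum_{f\in\mathcal B_v}\ord_v(f;W)\le\dim V\cdot\hgt(W).
\]
\end{prop}

\begin{proof}
All terms are non-negative, so we may assume that each $\mathcal B_v$ is a basis. Fix a basis $f_1,\dots,f_k$ of $V$. The elements of $\mathcal B_v$ are independent linear forms in $f_1,\dots,f_k$. As the $f_j$ are independent over $K$, the vector $(f_{1,\nu},\dots,f_{k,\nu})$ avoids any given proper subspace of $K^k$ for almost all $\nu$. Apply the Subspace Theorem, divide by $H_\nu$, take the limit and let $\delta\to0$. We get
\[
\sum_{v\in S}\sum_{f\in\mathcal B_v}\ord_v(f;V)\le k\hgt(V).
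\]
Now extend $f_1,\dots,f_k$ to a basis of $W$. The maxima at the places outside $S$ can only increase, so
\[
\hgt(V)+\sum_{v\in S}\big(\ord_v(V)-\ord_v(W)\big)\le\hgt(W).
\]
The proposition follows from these two inequalities.
\end{proof}
\end{npar}

\begin{npar}{Hilbert polynomials}\label{par:hilbert}
Let $W_1,\dots,W_k$ be spaces contained in a subfield of transcendence degree at most $\tau$ over $K$. When all the $m_i$ are large, $\dim(W_1^{m_1}\cdots W_k^{m_k})$ is a non-zero polynomial in $m_1,\dots,m_k$ of total degree at most $\tau$, and its homogeneous part of highest degree has non-negative coefficients. Indeed, it is the Hilbert polynomial of a multiprojective variety of dimension at most $\tau$ (see \cite{vdW}, \cite[\S4]{HHRT}). We shall have no control on the size of these coefficients.
\end{npar}

\subsection{From few places to all places}

In Runge's method one looks for a single function that is small at all the places of $S$, which in general requires $S$ to be small (see \cite{Levin}). The next result says that, up to an arbitrarily small loss, it is enough to succeed for a bounded number of places at a time.

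\begin{theorem}\label{thm:runge}
Let $0<\theta<1$, and let $\tau,k\ge1$ be integers with $(1-\theta)^k<\theta^\tau/2$. Let $W$ be a space contained in a subfield of transcendence degree at most $\tau$ over $K$, and let $(t_v)_{v\in S}$ be real numbers. Suppose that for every $\Sigma\subset S$ with $\#\Sigma\le k$ there is a non-zero $f_\Sigma\in W$ such that $\ord_v(f_\Sigma;W)\ge t_v$ for all $v\in\Sigma$. Then
\[
(1-\theta)^2\sum_{v\in S}t_v\le\hgt(W).
\]
\end{theorem}

\begin{proof}
We may replace $t_v$ by $\max\{t_v,0\}$. By \ref{par:hilbert} there is $m\ge1$ such that $\dim W^{\lfloor\theta m\rfloor}\ge\frac12\theta^\tau\dim W^m$. Put $m':=m-\lfloor\theta m\rfloor\ge(1-\theta)m$. For $\Sigma\subset S$ consider the subspace
\[
V_\Sigma:=\{f\in W^m:\ \ord_v(f;W^m)\ge m't_v\text{ for all }v\in\Sigma\}.
\]
If $\#\Sigma\le k$, it contains $f_\Sigma^{m'}W^{\lfloor\theta m\rfloor}$, and hence
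\begin{equation}\label{eq:large}
\dim V_\Sigma>(1-\theta)^k\dim W^m .
\end{equation}

Start from $\Sigma=\emptyset$. As long as some $v\in S$ satisfies $\dim V_{\Sigma\cup\{v\}}<(1-\theta)\dim V_\Sigma$, add it to $\Sigma$. By \eqref{eq:large} this can be done fewer than $k$ times. We thus reach a non-zero $V=V_\Sigma$ such that
\[
\dim V_{\Sigma\cup\{v\}}\ge(1-\theta)\dim V\qquad\text{for all }v\in S .
\]
Apply Proposition \ref{prop:subspace} to $V\subset W^m$, with $\mathcal B_v$ a basis of $V_{\Sigma\cup\{v\}}$. It gives $(1-\theta)m'\sum_vt_v\le m\hgt(W)$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

From now on $q\ge1$ and $\epsilon$ are fixed. We may assume $0<\epsilon\le1$.

\subsection{Exceptional elements}

\begin{npar}{Notation}
Let $K$, $S$ and $\KK$ be as in \ref{par:field}. We identify $x\in\KK$ with the sequence of points $(1:x_\nu)$. Put $W_x:=K+Kx$ and $\hgt(x):=\hgt(W_x)=\lim h(x_\nu)/H_\nu$. For $x\ne y$ put
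\[
\ell_v(x,y):=\ord_v(x-y;W_xW_y)=\lim\lambda_v(x_\nu,y_\nu)/H_\nu .
\]
For distinct $x,y,z$ the triangle inequality gives
\begin{equation}\label{eq:ultra}
\ell_v(x,y)\ge\min\{\ell_v(x,z),\ell_v(y,z)\}.
\end{equation}
Fix $a=(a_1,\dots,a_q)\in\KK^q$. Put $A:=W_{a_1}\cdots W_{a_q}$ and $\hgt(a):=\hgt(A)$. For $x$ distinct from the $a_b$, put $\rho_v(x):=\max_b\ell_v(x,a_b)$.

\begin{deff}
An element $x\in\KK\setminus\{a_1,\dots,a_q\}$ is \emph{exceptional} if
\[
\sum_{v\in S}\rho_v(x)\ge(2+\epsilon)\hgt(x)+\epsilon\hgt(a).
\]
\end{deff}
\end{npar}

\begin{npar}{Three propositions}
The constants below do not depend on $K$, $S$, the scale or $a$.

\begin{prop}\label{prop:height}
There is $C_0=C_0(q,\epsilon)$ such that every exceptional $x$ satisfies $\hgt(x)\le C_0\hgt(a)$.
\end{prop}

\begin{prop}\label{prop:independent}
There is $n=n(q,\epsilon)$ such that, if $\hgt(a)=1$, no $n$ exceptional elements are algebraically independent over $K(a)$.
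\end{prop}

\begin{prop}\label{prop:dependent}
For every integer $\tau\ge1$ there is an integer $N_0=N_0(q,\epsilon,\tau)$ with the following property. If $\hgt(a)=1$, and $x_1,\dots,x_N$ are distinct exceptional elements such that $K(a,x_1,\dots,x_N)$ has transcendence degree at most $\tau$ over $K$, then $N\le N_0$.
\end{prop}

We grant them for the moment. The first two are proved in Section \ref{sec:independent} and the third in Section \ref{sec:dependent}.
\end{npar}

\subsection{Conclusion}

Let $N$ be an integer larger than $C_0$ and than $N_0(q,\epsilon,q+n)$. Fix $K$ and $S$.

We shall deal with finitely many sequences of points of $\P^1(K)$. A fixed element of $\GL_2(K)$ changes $h$ and the $\lambda_v$, $v\in S$, by bounded amounts, which disappear in the limit. So we may assume that each of these sequences differs from $(0:1)$ for almost all $\nu$, and thus defines an element of $K^*$.

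Suppose that assertion (1) of Theorem \ref{thm:main} fails for every $c$. For each $\nu$ we find $a_\nu$ and $x_\nu$ satisfying \eqref{eq:main} with $c=\nu$, and such that $h(x_\nu)>Nh(a_\nu)$. By \eqref{eq:liouville}, $H_\nu:=h(x_\nu)$ tends to infinity. For this scale $x$ is exceptional, $\hgt(x)=1$ and $\hgt(a)\le1/N$. This contradicts Proposition \ref{prop:height}. Hence (1) holds for some $c_0$, and then for all $c\ge c_0$.

Suppose now that assertion (2) fails for every $c\ge c_0$. For each $\nu$ we find $a_\nu$ and $N+1$ distinct solutions of \eqref{eq:main} with $c=c_0+\nu$. By (1) and \eqref{eq:liouville}, $H_\nu:=h(a_\nu)$ tends to infinity. For this scale $\hgt(a)=1$, and by (1) the solutions define $N+1$ distinct exceptional elements of $\KK$. By Proposition \ref{prop:independent}, they generate with $a$ a field of transcendence degree at most $q+n$. This contradicts Proposition \ref{prop:dependent}. \qed

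\section{Large points and independent points}\label{sec:independent}

\subsection{Absorbing the targets: proof of Proposition \ref{prop:height}}

The argument of this subsection is that of Steinmetz \cite{Steinmetz} and Vojta \cite{Vojta}. For $\delta>0$ and an integer $u\ge1$, let $J(u,\delta)$ be the least positive integer $J$ with $(1+\delta)^J>(Ju+1)^q$. For fixed $q$ and $\delta$ we have $J(u,\delta)=O(\log 2u)$.

\begin{lem}\label{lem:steinmetz}
There is an integer $E\ge0$ such that $E+u\le J(u,\delta)\,u$ and $\dim A^{E+u}\le(1+\delta)\dim A^E$.
\end{lem}

\begin{proof}
Put $J=J(u,\delta)$. If the inequality failed for $E=0,u,\dots,(J-1)u$, we would have $\dim A^{Ju}>(1+\delta)^J$. But $A^{Ju}$ is spanned by $(Ju+1)^q$ monomials.
\end{proof}

Take $u=1$ and $\delta=\epsilon/4$, and let $J=J(1,\delta)$ and $E$ be as in the lemma. Let $x$ be exceptional and put $W:=A^{E+1}W_x$. Then $\dim W\le2(1+\delta)\dim A^E$.

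For $v\in S$ choose $b$ with $\rho_v(x)=\ell_v(x,a_b)$. The subspace $(x-a_b)A^E$ of $W$ has dimension $\dim A^E$, and $\ord_v(\,\cdot\,;W)\ge\rho_v(x)$ on it. Proposition \ref{prop:subspace}, with $V=W$, gives
\[
\sum_{v\in S}\rho_v(x)\le\Big(2+\frac\epsilon2\Big)\big(\hgt(x)+J\hgt(a)\big).
\]
Hence $\hgt(x)\le(6J/\epsilon)\hgt(a)$. \qed

\subsection{Sharing the targets: proof of Proposition \ref{prop:independent}}

Two points close to the same target are close to each other. We use this to construct functions of $n$ points whose degree in the targets is $o(n)$.

\begin{npar}{Choice of the parameters}
Put $\delta:=\epsilon/8$, so that $2(1+\delta)/(1-2\delta)\le2+\epsilon$. Put $u:=\lceil n^{2/3}\rceil$ and $J:=J(u,\delta)$. Choose $n$ so large that
\begin{equation}\label{eq:choicen}
q^2n/u^2\le\delta,\qquad 3Ju<\epsilon n .
\end{equation}
Suppose that $x_1,\dots,x_n$ are exceptional and algebraically independent over $K(a)$. Let $E$ be given by Lemma \ref{lem:steinmetz} and put $W:=A^{E+u}W_{x_1}\cdots W_{x_n}$. Then
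\[
\dim W\le(1+\delta)2^n\dim A^E,\qquad\hgt(W)\le Ju+\sum_i\hgt(x_i).
\]
\end{npar}

\begin{npar}{Functions small at a given place}
Fix $v\in S$. For each $i$ choose $b(i)$ with $\rho_v(x_i)=\ell_v(x_i,a_{b(i)})$. Order the indices so that $\rho_v(x_i)$ is non-increasing.

For $T\subset\{1,\dots,n\}$ we use the bracketing rule of Greene and Kleitman \cite{GK}. Go through the elements $i$ of $T$ in order. Match $i$ with the last index $j$ before $i$ which is outside $T$, has $b(j)=b(i)$, and is not yet matched, if there is one. Put $y_i:=x_j$ if $i$ is matched with $j$, and $y_i:=a_{b(i)}$ if $i$ is unmatched. Define
\[
f_T:=\prod_{i\in T}(x_i-y_i).
\]
This is a polynomial over $K(a)$ of degree at most $1$ in each $x_i$. For the lexicographic order in which later variables are larger, its leading monomial is $\prod_{i\in T}x_i$. So the $f_T$ are linearly independent over $K(a)$. By \eqref{eq:ultra} and the choice of the order, $\ell_v(x_i,y_i)\ge\rho_v(x_i)$ for all $i\in T$.

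Call $T$ \emph{good} if at most $u$ of its elements are unmatched. If $T$ is good and $f\in A^E$, then $ff_T\in W$ and
\[
\ord_v(ff_T;W)\ge\sum_{i\in T}\rho_v(x_i).
\]

Now choose $T$ uniformly at random. Let $n_b$ be the number of indices with $b(i)=b$. Among these, the number of unmatched elements of $T$ is the maximum of a simple random walk starting from $0$: it has $n_b$ steps, equal to $+1$ on $T$ and $-1$ off $T$. By Kolmogorov's inequality this maximum exceeds $u/q$ with probability at most $q^2n_b/u^2$. By \eqref{eq:choicen}, $T$ is good with probability at least $1-\delta$. Thus each $i$ belongs to at least $(1/2-\delta)2^n$ good sets.
\end{npar}

\begin{npar}{End of the proof}
Let $\mathcal B_v$ consist of the $ff_T$, with $T$ good and $f$ in a basis of $A^E$. These elements are linearly independent over $K$. Proposition \ref{prop:subspace}, with $V=W$, gives
\[
\Big(\frac12-\delta\Big)\sum_{i}\sum_{v\in S}\rho_v(x_i)\le(1+\delta)\Big(Ju+\sum_i\hgt(x_i)\Big).
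\]
Since the $x_i$ are exceptional, we obtain $\epsilon n\le(2+\epsilon)Ju$. This contradicts \eqref{eq:choicen}. \qed
\end{npar}

\section{Points in a field of bounded transcendence degree}\label{sec:dependent}

In this section we prove Proposition \ref{prop:dependent}, whose notation we keep. Put
\[
M:=\Big\lfloor\Big(\frac N{6\tau}\Big)^{1/\tau}\Big\rfloor-1 .
\]
We may assume that $N$ is so large that $M\ge1$.

\subsection{Upper bound for the closest approximations}

We first show that, after discarding at most half of the points, the closest point at each place accounts for a negligible part of the total approximation.

\begin{lem}\label{lem:max}
There is $I\subset\{1,\dots,N\}$ with $\#I\ge N/2$ such that the numbers $\bar\rho_v:=\max_{i\in I}\rho_v(x_i)$ satisfy
\[
\sum_{v\in S}\bar\rho_v\le\frac{2(1+C_0)N}M .
\]
\end{lem}

\begin{proof}
Put $B_i:=AW_{x_i}$ and $B:=B_1\cdots B_N$. By Proposition \ref{prop:height}, $\hgt(B)\le(1+C_0)N$.

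Consider the part of highest degree of the Hilbert polynomial of $B_1,\dots,B_N$. By \ref{par:hilbert}, up to a positive factor it is $\sum_\alpha p_\alpha m_1^{\alpha_1}\cdots m_N^{\alpha_N}$, where $p_\alpha\ge0$, $\sum p_\alpha=1$ and $\alpha_1+\dots+\alpha_N\le\tau$. Let $\pi_i$ be the sum of the $p_\alpha$ with $\alpha_i>0$. Then $\sum_i\pi_i\le\tau$, so the set
\[
I:=\{i:\ \pi_i\le2\tau/N\}
\]
has at least $N/2$ elements. For $i\in I$, as $m\to\infty$,
\[
\frac{\dim(B^mB_i^{Mm})}{\dim B^m}\longrightarrow\sum_\alpha p_\alpha(1+M)^{\alpha_i}\le1+\pi_i(1+M)^\tau\le\frac43 .
\]
Fix $m\ge1$ such that this ratio is at most $3/2$ for all $i\in I$.

Let $v\in S$. Choose $i\in I$ and $b$ with $\ell_v(x_i,a_b)=\bar\rho_v$. Then $z:=x_i-a_b$ satisfies $\ord_v(z;B_i)\ge\bar\rho_v$. Choose also $z_0\in B_i$ with $\ord_v(z_0;B_i)=0$. The subspaces $z^{Mm}B^m$ and $z_0^{Mm}B^m$ of $B^mB_i^{Mm}$ both have dimension $\dim B^m$. So their intersection has dimension at least $\frac12\dim B^m$, and the same holds for
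\[
\{f\in B^m:\ z_0^{Mm}f\in z^{Mm}B^m\}.
\]
Every element $f$ of this subspace satisfies $\ord_v(f;B^m)\ge Mm\bar\rho_v$. Proposition \ref{prop:subspace}, with $V=W=B^m$, now gives $\frac12Mm\sum_v\bar\rho_v\le m\hgt(B)$.
\end{proof}

\subsection{Pairing the points: proof of Proposition \ref{prop:dependent}}

\begin{npar}{Types}
Choose $0<\theta<1$ with $2(1-\theta)^{-3}\le2+\epsilon$. Then choose $k\ge1$ with $(1-\theta)^k<\theta^\tau/2$. These numbers depend only on $\epsilon$ and $\tau$.

We attach to each $i\in I$ a \emph{type} at each $v\in S$. If $\rho_v(x_i)\le\bar\rho_v/N$, the type is called null. Otherwise it is a pair $(b,j)$, where $b$ is chosen so that $\rho_v(x_i)=\ell_v(x_i,a_b)$, and the integer $j\ge0$ is defined by
\[
(1-\theta)^{j+1}\bar\rho_v<\rho_v(x_i)\le(1-\theta)^j\bar\rho_v .
\]
The number of types at a given place is at most
\[
\Lambda:=1+q\,(1+\theta^{-1}\log N).
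\]
If $i\ne i'$ have the same non-null type at $v$, then \eqref{eq:ultra} gives
\begin{equation}\label{eq:pair}
\ell_v(x_i,x_{i'})\ge\frac{1-\theta}2\big(\rho_v(x_i)+\rho_v(x_{i'})\big).
\end{equation}
\end{npar}

\begin{npar}{A function small at $k$ places}
Put $W:=\prod_{i\in I}W_{x_i}$, and let $\Sigma\subset S$ have at most $k$ elements. Divide $I$ into at most $\Lambda^k$ classes according to the types at the places of $\Sigma$. Split each class into pairs, leaving at most one element aside. Let $f_\Sigma$ be the product of the differences $x_i-x_{i'}$ over all these pairs. It belongs to $W$, and it is non-zero because the $x_i$ are distinct.

Let $v\in\Sigma$. The indices left aside contribute at most $\Lambda^k\bar\rho_v$ to $\sum_{i\in I}\rho_v(x_i)$, and those of null type at $v$ contribute at most $\bar\rho_v$. By \eqref{eq:pair},
\[
\ord_v(f_\Sigma;W)\ge t_v:=\frac{1-\theta}2\Big(\sum_{i\in I}\rho_v(x_i)-(\Lambda^k+1)\bar\rho_v\Big).
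\]
The number $t_v$ does not depend on $\Sigma$.
\end{npar}

\begin{npar}{End of the proof}
Theorem \ref{thm:runge} applies. By the choice of $\theta$ it gives
\[
\sum_{i\in I}\sum_{v\in S}\rho_v(x_i)-(\Lambda^k+1)\sum_{v\in S}\bar\rho_v\le(2+\epsilon)\sum_{i\in I}\hgt(x_i).
\]
The $x_i$ are exceptional and $\hgt(a)=1$, so $\epsilon\,\#I\le(\Lambda^k+1)\sum_v\bar\rho_v$. With Lemma \ref{lem:max} this becomes
\[
\epsilon M\le4(1+C_0)(\Lambda^k+1).
\]
The left-hand side grows like $N^{1/\tau}$ and the right-hand side like $(\log N)^k$, with constants depending only on $q$, $\epsilon$ and $\tau$. Hence $N$ is bounded in terms of $q$, $\epsilon$ and $\tau$. This proves Proposition \ref{prop:dependent}, and completes the proofs of Theorems \ref{thm:disc}, \ref{thm:res}, \ref{thm:main} and \ref{thm:cluster}. \qed
\end{npar}

\end{document}
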